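\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\bc{\mathbb C}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\cR{\mathcal R}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\spec{Spec}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\ric{Ric}

\title{Affine algebraicity of hyperk\"ahler integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a hyperk\"ahler manifold which, in one complex structure $I$, is a scale-invariant integrable system. When $M$ is a moduli space of Higgs bundles, a second complex structure $J$ turns it into a character variety. Work of Gaiotto--Moore--Neitzke and of Kontsevich--Soibelman predicts that $(M,J)$ is an affine variety in general. We prove this for all smooth scale-invariant systems with proper moment map. The $J$-holomorphic functions of at most exponential growth form a finitely generated algebra with spectrum $M$, and the resulting variety is log Calabi--Yau with maximal boundary.

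The main step is a sharp gradient estimate for the moment map of a rotating circle action. It requires no bound on the curvature and no description of the metric at infinity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $(M,g,I,J,K)$ be a connected hyperk\"ahler manifold of real dimension $4n>0$, with K\"ahler forms $\omega_I,\omega_J,\omega_K$. Suppose that a circle acts isometrically on $M$, fixing $\omega_I$ and rotating $\omega_J+i\omega_K$ with nonzero weight. We scale its generator $V$ so that
\[
 L_V\omega_I=0,\qquad L_V(\omega_J+i\omega_K)=i(\omega_J+i\omega_K).
\]
A \emph{moment map} is a function $\mu$ with $V=I\nabla\mu$. We call $M$ a \emph{rotating manifold} if it has a moment map that is proper and bounded below, and we then normalize it by $\min\mu=0$. On a moduli space of Higgs bundles, $\mu$ is the energy of the harmonic metric, up to scale and an additive constant.

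Fix a point $o$ with $\mu(o)=0$, let $r$ be the distance from $o$, and put $B_R=\{r<R\}$. For $k\geq0$ we define
\[
 \cE_k=\bigl\{f\text{ holomorphic on }(M,J):\ |f|\leq C_f\,e^{kr}\text{ for some }C_f\bigr\},
 \qquad \cE=\bigcup_k\cE_k .
\]
The algebra $\cE$ of \emph{functions of exponential growth} depends only on $g$ and $J$. We write $\Omega=\omega_K+i\omega_I$ for the holomorphic symplectic form of $(M,J)$, and $\Theta=\Omega^n$.

\subsection{Main results}

We say that a rotating manifold is a \emph{scale-invariant integrable system} if there is a proper $I$-holomorphic map $h=(h_1,\dots,h_n)\colon M\to\bc^n$ with $Vh_j=ia_jh_j$ for some $a_j>0$. This covers every proper equivariant Lagrangian fibration over an affine cone with positive weights, as one sees by composing with a homogeneous Noether normalization of the cone. We will not need the $h_j$ to Poisson commute.

\begin{theorem}\label{thm:main}
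Let $M$ be a scale-invariant integrable system.
\begin{enumerate}
\item The algebra $\cE$ is finitely generated, and evaluation is a biholomorphism from $(M,J)$ onto the smooth affine variety $\spec\cE$.
\item The form $\Omega$ is algebraic.
\item The variety $\spec\cE$ is log Calabi--Yau with maximal boundary. That is, let $\overline M$ be any smooth projective compactification with simple normal crossings boundary $D$. Then $H^0(\overline M,m(K_{\overline M}+D))=\bc\,\Theta^{\otimes m}$ for all $m\geq1$, and some point of $\overline M$ lies on $2n$ components of the polar divisor of\, $\Theta$.
\end{enumerate}
\end{theorem}

The fibration enters the proof only through the compactness of the fixed locus and a bound on volumes. That bound is also necessary.

\begin{theorem}\label{thm:criterion}
Let $M$ be a rotating manifold with compact fixed locus. Then $(M,J)$ underlies a smooth affine variety with coordinate ring $\cE$ if and only if
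\begin{equation}\label{eq:growth}
 \vol\{\mu\leq T\}=O(T^n)\qquad\text{as }T\to\infty .
\end{equation}
\end{theorem}

Both results rest on the following inequality, which holds on every rotating manifold.

\begin{theorem}\label{thm:gradient}
On a rotating manifold we have $|\nabla\mu|^2\leq2\mu$. In particular, the metric is complete.
\end{theorem}

The constant $2$ is optimal (Example~\ref{ex:flat}), and no larger constant would serve our purpose. The inequality says exactly that $\sqrt\mu$ is plurisubharmonic on $(M,J)$.

\subsection{History and motivation}

Hitchin \cite{Hit} constructed a hyperk\"ahler metric on the moduli space of Higgs bundles on a curve. In the structure $I$ this space is an integrable system, and in the structure $J$ it is a character variety; see also \cite{Sim}. Biquard and Boalch \cite{BB} extended this picture to connections with irregular singularities, and \cite{Boa} surveys the resulting spaces. In all of these examples the affine structure is supplied by the Riemann--Hilbert correspondence. The complex manifold $(M,J)$ alone does not determine an algebraic structure, since it also underlies the moduli space of algebraic connections, which is usually not affine.

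Hyperk\"ahler integrable systems also arise as moduli spaces of four-dimensional $\mathcal N=2$ field theories on a circle \cite{SW,GMN10}, and the conformal theories give scale-invariant ones. Here no description by local systems is assumed. Nevertheless $(M,J)$ is expected to be an affine variety, whose regular functions are spanned by the expectation values of line operators; see Gaiotto--Moore--Neitzke \cite{GMN13}. Kontsevich and Soibelman \cite{KS} make related predictions for complex integrable systems, in terms of mirror symmetry and log Calabi--Yau varieties. The problem we address is to deduce the existence of this affine structure from the hyperk\"ahler geometry. We know of no earlier general result of this kind. For $n=1$, hyperk\"ahler rotation between certain log Calabi--Yau surfaces and elliptic surfaces was studied by Collins, Jacob and Lin \cite{CJL}. For character varieties, the log Calabi--Yau property was proved in rank two on punctured surfaces by Whang \cite{Wha}, and \cite{PW} is a recent study of their boundary. We use the term log Calabi--Yau in the sense of \cite{GHK}.

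The problem is also an instance of Yau's question of which complete Ricci-flat K\"ahler manifolds can be compactified \cite{Yau}. A standard approach to that question uses functions of polynomial growth. See Mok \cite{Mok}, Ni \cite{Ni} and Liu \cite{Liu} for manifolds with nonnegative bisectional curvature, and Donaldson--Sun \cite{DS} for Ricci-flat manifolds with Euclidean volume growth. That approach cannot work here, because in Theorem~\ref{thm:main} every $J$-holomorphic function of polynomial growth is constant (Proposition~\ref{prop:dimension}).

We use instead Demailly's characterization of affine varieties \cite{Dem85}, which asks for a plurisubharmonic exhaustion of finite Monge--Amp\`ere mass. It has been known since \cite{HKLR} that $\mu$ is a K\"ahler potential for $\omega_J$, but $\mu$ has infinite mass. Our main contribution is that its square root is still plurisubharmonic. On Hitchin's original moduli space this is visible from the definition of the $L^2$-metric. In general we prove it by a maximum principle with a barrier, in the manner of Cheng and Yau \cite{CY}. In place of the Laplacian we take the trace of the Hessian over the quaternionic line spanned by $V$. An identity of Berger then cancels the curvature term, and the sharp constant comes out. The subsequent count of holomorphic functions by their order of vanishing is the classical argument of Poincar\'e and Siegel, as used in \cite{Mok,Dem85,Ni}.

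We do not treat the whole of the prediction. We assume that $M$ is smooth and that $\mu$ is proper. Systems without a circle action, such as those with nonzero complex masses, are not covered, and we do not construct a distinguished basis of $\cE$.

\subsection{Structure of the paper}

Section~\ref{sec:rotating} contains the local geometry of rotating actions, and Section~\ref{sec:analysis} states the analytic results that we quote. Theorem~\ref{thm:gradient} is proved in Section~\ref{sec:gradient} and Theorem~\ref{thm:criterion} in Section~\ref{sec:functions}. In Section~\ref{sec:consequences} we deduce Theorem~\ref{thm:main} and compare $\spec\cE$ with the character variety.

\section{Rotating circle actions}\label{sec:rotating}

We fix some conventions. We have $IJ=K$ and $\omega_I=g(I\cdot,\cdot)$, and likewise for $J$ and $K$. From now on, complex-analytic terms refer to $J$ unless we say otherwise. We put
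\[
 N=2n=\dim_\bc M,\qquad \omega=\omega_J,\qquad d^c=i(\bar\partial-\partial).
\]
For a real function $u$ and a tangent vector $X$,
\begin{equation}\label{eq:ddc}
\begin{aligned}
 dd^cu(X,JX)&=\nabla^2u(X,X)+\nabla^2u(JX,JX),\\
 (du\wedge d^cu)(X,JX)&=du(X)^2+du(JX)^2 .
\end{aligned}
\end{equation}
The metric is Ricci-flat. The form $\Theta$ is parallel, so $|\Theta\wedge\overline\Theta|$ is a constant multiple of the Riemannian measure. Functions are integrated against this measure unless another is shown. The sectional curvature of an orthonormal pair is $\sec(X,Y)=\langle R(X,Y)Y,X\rangle$.

The next two lemmas are known; see \cite{HKLR} for the first, and \cite[Chapter 14]{Bes} for the second, which goes back to Berger. We include the proofs because the constants matter.

\begin{lemma}\label{lem:hessian}
Let $H$ be the Hessian of $\mu$, regarded as a symmetric endomorphism of $TM$. Then
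\[
 \nabla V=IH,\qquad HI=IH,\qquad HJ=J(1-H),\qquad HK=K(1-H).
\]
In particular, $dd^c\mu=\omega$.
\end{lemma}

\begin{proof}
Differentiating $V=I\nabla\mu$ gives $\nabla V=IH$. For a parallel endomorphism $P$ we have $L_VP=[P,\nabla V]$. Thus $L_VI=0$ gives $HI=IH$. The relation $L_VJ=-K$ reads $JIH-IHJ=-K$, and multiplying on the left by $I$ gives $JH+HJ=J$. Multiplying by $I$ once more gives $KH+HK=K$. The last claim follows from \eqref{eq:ddc}.
\end{proof}

\begin{lemma}\label{lem:berger}
For every unit vector $\nu$, we have $\sec(\nu,I\nu)+\sec(\nu,J\nu)+\sec(\nu,K\nu)=0$.
\end{lemma}

\begin{proof}
The operators $R(X,Y)$ commute with each $P\in\{I,J,K\}$. By the pair symmetry of $R$, this gives $R(PX,PY)=R(X,Y)$. Hence $R(I\nu,J\nu)=-R(\nu,K\nu)$, and so
\[
 \langle R(I\nu,J\nu)K\nu,\nu\rangle=-\sec(\nu,K\nu).
\]
Sum over the cyclic permutations of $I,J,K$ and apply the first Bianchi identity.
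\end{proof}

\begin{example}\label{ex:flat}
Let $M=T^*A$ for a flat complex torus $A$ of dimension $n$, with the circle rotating the fibers. Then $\mu$ is half the squared length of a covector, and $|\nabla\mu|^2=2\mu$. Projection to a fiber makes $M$ a scale-invariant integrable system. Here $(M,J)\cong(\bc^\times)^{2n}$, and $\cE$ is the ring of Laurent polynomials.

Flat $\bc^{2n}$ with the scalar action is also a rotating manifold, with $\mu=|x|^2/4$. It does not satisfy \eqref{eq:growth}. Its algebra $\cE$ contains the exponential of every $J$-linear form, so it is not finitely generated.
\end{example}

\section{Analytic background}\label{sec:analysis}

We first record four standard estimates for manifolds with nonnegative Ricci curvature.

\begin{theorem}\label{thm:ricci}
Let $X$ be a complete noncompact Riemannian manifold with $\ric\geq0$. Let $B\subset 2B$ be concentric balls of radii $R$ and $2R$. The following hold, with constants depending only on $\dim X$ and, in \textup{(1)}, on $p$.
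\begin{enumerate}
\item If $u\geq0$ is locally Lipschitz and subharmonic on $2B$, and $0<p\leq2$, then
\[
 \sup_Bu^p\leq \frac{C}{\vol(2B)}\int_{2B}u^p .
\]
\item If $u\geq0$ is locally Lipschitz and superharmonic on $2B$, then
\[
 \frac1{\vol(B)}\int_Bu\leq C\inf_Bu .
\]
\item If $u$ is harmonic on $2B$, then $\sup_B|\nabla u|\leq CR^{-1}\sup_{2B}|u|$.
\item There is a smooth function $\chi\colon X\to[0,1]$, equal to $1$ on $B$ and supported in $2B$, with $|\Delta\chi|\leq CR^{-2}$.
\end{enumerate}
\end{theorem}

\begin{proof}
These are the mean value inequality \cite{LS}, the weak Harnack inequality \cite{SC}, the gradient estimate \cite{CY}, and the cutoff functions of \cite{CC}.
\end{proof}

We need two ways to construct holomorphic forms of top degree.

\begin{theorem}\label{thm:L2}
Let $X$ be a Stein manifold of dimension $N$, and let $\phi$ be a plurisubharmonic function on $X$.
\begin{enumerate}
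\item Suppose that $dd^c\phi$ dominates a K\"ahler form. Let $v$ be a smooth $\bar\partial$-closed $(N,1)$-form with compact support, on which $\phi$ is bounded. Then $v=\bar\partial u$ for an $(N,0)$-form $u$ with $\int_X e^{-\phi}|u\wedge\bar u|<\infty$.
\item Suppose that $\phi$ is smooth. Let $s=(s_1,\dots,s_N)\colon X\to\bc^N$ be a local biholomorphism, and let $x\in s^{-1}(0)$. There is a holomorphic $N$-form $u$, equal to $ds_1\wedge\dots\wedge ds_N$ at $x$, with
\[
 \int_X e^{-\phi}\prod_{j=1}^N(1+|s_j|^2)^{-2}\,|u\wedge\bar u|\leq C_N\,e^{-\phi(x)} .
\]
Here $C_N$ depends only on $N$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is H\"ormander's estimate in the form given in \cite{Dem82}. The theorem of Ohsawa and Takegoshi \cite{OT} extends top-degree forms from a smooth hypersurface $\{s_j=0\}$ of a Stein manifold, with a universal constant, at the cost of the factor $(1+|s_j|^2)^{-2}$ in the weight. Part (2) follows by applying it $N$ times, starting from the indicator function of $x$ on the discrete set $s^{-1}(0)$.
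\end{proof}

Now let $\varphi$ be a smooth strictly plurisubharmonic exhaustion of a connected complex manifold $X$ of dimension $N$, with compact critical set. For large $t$, let $\sigma_t$ be the positive measure on $\{\varphi=t\}$ defined by $d^c\varphi\wedge(dd^c\varphi)^{N-1}$. Its mass is $\int_{\{\varphi<t\}}(dd^c\varphi)^N$. By the Lelong--Jensen formula \cite{Dem85}, $\int v\,d\sigma_t$ is nondecreasing in $t$ whenever $v\geq0$ is plurisubharmonic.

\begin{definition}
A holomorphic function $f$ on $X$ is \emph{$\varphi$-polynomial} if $\int\log^+|f|\,d\sigma_t=O(t)$.
\end{definition}

\begin{theorem}[Demailly]\label{thm:demailly}
Suppose that $\varphi$ satisfies the following conditions.
\begin{enumerate}
\item[(a)] $\int_X(dd^c\varphi)^N<\infty$.
\item[(b)] The K\"ahler form $\beta=dd^ce^\varphi$ has $\ric(\beta)\geq-\frac12dd^c\psi$ for a continuous function $\psi$ with $\psi\leq A\varphi+A'$, where $A,A'\geq0$ are constants.
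\item[(c)] The function $\varphi$ has finitely many critical points.
\end{enumerate}
Then $X$ underlies a smooth affine variety. Its regular functions are the holomorphic functions that are quotients of two $\varphi$-polynomial functions.
\end{theorem}

\begin{proof}
This is \cite[Th\'eor\`eme 9.1]{Dem85}.
\end{proof}

\section{The gradient estimate}\label{sec:gradient}

In this section $M$ is an arbitrary rotating manifold.

\subsection{Proof of Theorem~\ref{thm:gradient}}

Put $e=\frac12|V|^2=\frac12|\nabla\mu|^2$. At a point where $V\neq0$, let $\nu=V/|V|$, and define
\[
 \cL u=\nabla^2u(\nu,\nu)+\nabla^2u(I\nu,I\nu)+\nabla^2u(J\nu,J\nu)+\nabla^2u(K\nu,K\nu).
\]
If $u$ has a local maximum at such a point, then $\cL u\leq0$ there.

\begin{lemma}\label{lem:bochner}
At a point where $V\neq0$ and $\nabla e=\lambda\nabla\mu$ for a real number $\lambda$, we have
\[
 \cL\mu=2,\qquad \cL e=2\lambda^2+2(1-\lambda)^2 .
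\]
\end{lemma}

\begin{proof}
Since $\nabla e=H\nabla\mu$, the vector $\nabla\mu=-IV$ is an eigenvector of $H$ with eigenvalue $\lambda$. By Lemma~\ref{lem:hessian}, $H$ acts by $\lambda$ on $\nu$ and $I\nu$, and by $1-\lambda$ on $J\nu$ and $K\nu$. This gives $\cL\mu=2$.

A Killing field is a Jacobi field along every geodesic, so
\[
 \nabla^2e(X,X)=|\nabla_XV|^2-\langle R(V,X)X,V\rangle=|HX|^2-\langle R(V,X)X,V\rangle .
\]
Sum this over $X=\nu,I\nu,J\nu,K\nu$. The curvature terms add up to zero by Lemma~\ref{lem:berger}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gradient}]
Fix $T>\epsilon>0$ and put $s=\mu+\epsilon$. The set $\{s\leq T\}$ is compact. Let $c$ be the maximum on it of the function
\[
 e\cdot\Bigl(\frac1s-\frac1T\Bigr).
\]
We claim that $c\leq1$. We may assume that $c>0$. The maximum is then attained at a point $x$ with $s(x)<T$ and $V(x)\neq0$. Define
\[
 \eta(s)=(1-s/T)^{-1},\qquad b(s)=c\,s\,\eta(s).
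\]
Then $e\leq b(s)$ near $x$, with equality at $x$. Using $s\eta/T=\eta-1$, we find
\[
 b'=c\eta^2,\qquad b\,b''=2c^2\eta^3(\eta-1).
\]

All quantities below are evaluated at $x$. We have $\nabla e=b'\nabla\mu$, so Lemma~\ref{lem:bochner} applies with $\lambda=b'$. The vector $\nabla\mu$ is a multiple of $I\nu$, and $|\nabla\mu|^2=2e=2b$. Therefore
\[
 2b'^2+2(1-b')^2=\cL e\leq\cL(b(s))=b'\cL\mu+b''|\nabla\mu|^2=2b'+2b\,b''.
\]
This says that $2b'^2-3b'+1\leq b\,b''$. Substituting the formulas for $b'$ and $b\,b''$ gives
\[
 2c^2\eta^3+1\leq3c\eta^2 .
\]
By the inequality of arithmetic and geometric means, the left side is at least $3c^{4/3}\eta^2$. Hence $c\leq1$, as claimed.

We have shown that $e\leq s\,(1-s/T)^{-1}$ on $\{s<T\}$. Letting $T\to\infty$ and $\epsilon\to0$ gives $e\leq\mu$. It follows that the proper function $\sqrt{2\mu}$ is $1$-Lipschitz. Closed balls are therefore compact, and $M$ is complete.
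\end{proof}

\subsection{Some properties of rotating manifolds}

Since $\mu(o)=0$, Theorem~\ref{thm:gradient} gives
\begin{equation}\label{eq:distance}
 |\nabla\mu|\leq\sqrt{2\mu}\leq r .
\end{equation}
For the rest of the paper we put
\[
 \varphi=\sqrt{2\mu+1}.
\]
Thus $1\leq\varphi\leq r+1$ and $|\nabla\varphi|\leq1$.

\begin{proposition}\label{prop:psh}
We have $\varphi^{-3}\omega\leq dd^c\varphi\leq\varphi^{-1}\omega$. In particular, $(M,J)$ is Stein. Moreover, $\int_M(dd^c\varphi)^N$ is finite if and only if \eqref{eq:growth} holds.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:hessian},
\[
 dd^c\varphi=\varphi^{-1}\omega-\varphi^{-3}\,d\mu\wedge d^c\mu .
\]
By \eqref{eq:ddc} and Theorem~\ref{thm:gradient}, we have $0\leq d\mu\wedge d^c\mu\leq|\nabla\mu|^2\omega\leq(\varphi^2-1)\omega$. This proves the two inequalities. If $T$ is a regular value of $\mu$, then $d\mu$ restricts to zero on $\{\mu=T\}$, and two applications of Stokes' theorem give
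\[
 \int_{\{\mu<T\}}(dd^c\varphi)^N
 =(2T+1)^{-n}\int_{\{\mu=T\}}d^c\mu\wedge\omega^{N-1}
 =\frac{N!\,\vol\{\mu<T\}}{(2T+1)^{n}} .
\]
Regular values are dense, so the last claim follows.
\end{proof}

The estimate also gives a monotonicity formula, whose exponent is half the Euclidean one.

\begin{proposition}\label{prop:monotone}
Let $Z$ be either $M$ or an effective divisor on $(M,J)$, and let $p=\dim_\bc Z$. Let $m_Z(R)$ be the $2p$-dimensional volume of $Z\cap B_R$, counted with multiplicity. Then $m_Z(R)/R^p$ is nondecreasing. In particular,
\begin{equation}\label{eq:lower}
 \vol(B_R)\geq\vol(B_1)\,R^{N}\qquad\text{for }R\geq1 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\zeta$ be a smooth nonincreasing function on $[0,\infty)$, constant near $0$ and with compact support. The current of integration over $Z$ is closed, and $\omega=dd^c\mu$. Integrating by parts against the Lipschitz function $\zeta(r)$ and using \eqref{eq:distance}, we obtain
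\[
 \int_Z\zeta(r)\,\omega^p=-\int_Z\zeta'(r)\,dr\wedge d^c\mu\wedge\omega^{p-1}
 \leq\frac1p\int_Z|\zeta'(r)|\,r\,\omega^p .
\]
In terms of $m=m_Z$, this reads $p\int|\zeta'(t)|\,m(t)\,dt\leq\int|\zeta'(t)|\,t\,dm(t)$. Here $|\zeta'|$ can be any nonnegative test function on $(0,\infty)$. Hence $t\,dm\geq p\,m\,dt$ as measures, which is the assertion.
\end{proof}

The following consequence is not needed later, but it shows what the estimate means near the minimum of $\mu$.

\begin{corollary}\label{cor:curvature}
Let $Y$ be a component of $\mu^{-1}(0)$ of real dimension $2n$. Then the K\"ahler manifold $(Y,g,I)$ has nonnegative holomorphic sectional curvature.
\end{corollary}

\begin{proof}
As a component of the zero set of $V$, the submanifold $Y$ is totally geodesic, with tangent space $\ker H$. Let $X$ be a unit vector tangent to $Y$, and put $\xi=JX$ and $\kappa=\sec(X,IX)=\sec(\xi,I\xi)$. Then $H\xi=\xi$. Along the geodesic $\gamma$ with initial velocity $\xi$, the Jacobi equation gives, in a parallel frame,
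\[
 V=tI\xi-\tfrac{1}{6}t^3R(I\xi,\xi)\xi+O(t^4).
\]
Since $(\mu\circ\gamma)'=\langle V,I\gamma'\rangle$, we get
\[
 |V|^2=t^2-\tfrac{1}{3}\kappa t^4+O(t^5),\qquad 2\mu=t^2-\tfrac{1}{12}\kappa t^4+O(t^5).
\]
Theorem~\ref{thm:gradient} now forces $\kappa\geq0$.
\end{proof}

\section{Functions of exponential growth}\label{sec:functions}

Let $M$ be a rotating manifold. It is complete, Ricci-flat and Stein, so Theorems~\ref{thm:ricci} and~\ref{thm:L2} apply to it. We show first that $\cE$ is large, and then that it is not too large when \eqref{eq:growth} holds. Constants written $C$ do not depend on the function $f$ under consideration or on $k$, while constants written $C_f$ may.

\subsection{Constructing functions}

Let $\cH$ be the space of holomorphic functions $f$ such that $\int_M|f|^2e^{-k\varphi}<\infty$ for some $k\geq0$.

\begin{lemma}\label{lem:L2}
If $f$ is holomorphic and $\int_M|f|^2e^{-kr}<\infty$, then $f\in\cE_k$. In particular, $\cH\subset\cE$.
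\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:ricci}(1) to $|f|$ with $p=2$. For $R\geq1$ it gives $\sup_{B_R}|f|^2\leq C_f\,e^{2kR}$. The second claim follows from $\varphi\leq r+1$.
\end{proof}

\begin{lemma}\label{lem:separate}
The functions in $\cH$ separate the points of $M$.
\end{lemma}

\begin{proof}
Let $x\neq y$. Choose a smooth function $f_0$ with compact support, equal to $1$ near $x$ and to $0$ near $y$. Choose a function $\phi_0$ with compact support, smooth away from $x$ and $y$, and equal to $N\log|z|^2$ near each of them in local coordinates $z$ centered there. By Proposition~\ref{prop:psh}, the weight $\phi=k\varphi+\phi_0$ satisfies $dd^c\phi\geq dd^c\varphi>0$ for large $k$.

Theorem~\ref{thm:L2}(1), applied to $\bar\partial(f_0\Theta)$, gives a function $u$ with $\bar\partial u=\bar\partial f_0$ and $\int|u|^2e^{-\phi}<\infty$. This function is holomorphic near $x$ and $y$, where $e^{-\phi}$ is not integrable, so it vanishes at both points. Hence $f=f_0-u$ lies in $\cH$, with $f(x)=1$ and $f(y)=0$.
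\end{proof}

\begin{lemma}\label{lem:average}
If $0\neq f\in\cE_k$, then for all $R\geq1$,
\[
 \frac1{\vol(B_R)}\int_{B_R}\bigl|\log|f|\bigr|\leq CkR+C_f .
\]
\end{lemma}

\begin{proof}
Choose $a\geq0$ with $\log|f|\leq kr+a$. The function $u=2kR+a-\log|f|$ is nonnegative and superharmonic on $B_{2R}$. Evaluating it at a fixed point of $B_1$ where $f\neq0$ shows that $\inf_{B_R}u\leq2kR+C_f$. Apply Theorem~\ref{thm:ricci}(2) to $\min(u,j)$ and let $j\to\infty$. This bounds the average of $u$ over $B_R$, and $|\log|f||\leq u+2kR+a$.
\end{proof}

\begin{corollary}\label{cor:division}
A holomorphic function on $M$ that is a quotient of two elements of $\cE$ lies in $\cE$.
\end{corollary}

\begin{proof}
Let $f=f_1/f_2$ be such a function, with $f_1,f_2\in\cE$ nonzero. Then $\log^+|f|$ is subharmonic and bounded by $|\log|f_1||+|\log|f_2||$. By Lemma~\ref{lem:average}, its average over $B_{2R}$ is $O(R)$. By Theorem~\ref{thm:ricci}(1), so is its supremum over $B_R$.
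\end{proof}

\subsection{Counting functions}

\begin{proposition}\label{prop:dimension}
Assume \eqref{eq:growth}. Then $\ord_o f\leq Ck$ for every nonzero $f\in\cE_k$. Consequently, any $N+1$ elements of $\cE$ are algebraically dependent, and $\cE_k=\bc$ for all small $k>0$.
\end{proposition}

\begin{proof}
By \eqref{eq:distance} we have $B_R\subset\{\mu\leq R^2/2\}$, so \eqref{eq:growth} gives $\vol(B_R)\leq CR^N$ for $R\geq1$. Let $Z$ be the divisor of $f$, and let $\chi$ be the cutoff function of Theorem~\ref{thm:ricci}(4) for $B_R$. By the Poincar\'e--Lelong formula and Lemma~\ref{lem:average},
\[
 2\pi\,m_Z(R)\leq\int_M\log|f|\,\Delta\chi\leq\frac{C}{R^2}\int_{B_{2R}}\bigl|\log|f|\bigr|
 \leq(CkR+C_f)\,R^{N-2}.
\]
Proposition~\ref{prop:monotone} gives $m_Z(1)\leq m_Z(R)/R^{N-1}$. Letting $R\to\infty$, we obtain $m_Z(1)\leq Ck$. Lelong's inequality in a fixed coordinate ball around $o$ gives $\ord_of\leq C\,m_Z(1)$, which proves the first claim.

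It follows that an element of $\cE_k$ is determined by its Taylor polynomial of degree $\lfloor Ck\rfloor$ at $o$. Hence $\cE_k=\bc$ when $Ck<1$, and $\dim\cE_k=O(k^N)$ as $k\to\infty$. If $f_0,\dots,f_N\in\cE_k$, their monomials of degree at most $d$ lie in $\cE_{dk}$. There are at least $d^{N+1}/(N+1)!$ such monomials, so they are linearly dependent for large $d$.
\end{proof}

\subsection{Comparing growth rates}

The next proposition is used both for the converse in Theorem~\ref{thm:criterion} and to study the boundary. It does not assume \eqref{eq:growth}.

\begin{proposition}\label{prop:log}
Suppose that $(M,J)$ underlies a smooth affine variety with coordinate ring $\cE$, and let $w\colon M\to\bc^\ell$ be a closed algebraic embedding. Then $\Omega$ is algebraic, and
\[
 \varphi\leq C\log(2+|w|).
\]
\end{proposition}

\begin{proof}
Holomorphic functions are harmonic. Theorem~\ref{thm:ricci}(3), applied to unit balls, shows that $|\nabla f|$ has exponential growth for every $f\in\cE$. The Poisson bivector $\Omega^{-1}$ is parallel, so $\cE$ is closed under the Poisson bracket. Thus $\Omega^{-1}$ is algebraic, and so are $\Omega$ and $\Theta$.

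Let $\cG$ be the Hilbert space of holomorphic functions with
\[
 \|f\|^2=\int_M|f|^2e^{-\varphi}(1+|w|^2)^{-2N}<\infty .
\]
Both $\varphi$ and $\log(1+|w|^2)$ are $O(r+1)$, so $\cG\subset\cE$ by Lemma~\ref{lem:L2}. The algebra $\cE$ has countable dimension, so $\cG$ is finite-dimensional by Baire's theorem. Let $f_1,\dots,f_q$ be an orthonormal basis of $\cG$.

Let $z=(z_1,\dots,z_N)$ consist of $N$ of the components of $w$. Define the regular function $\delta_z$ by $dz_1\wedge\dots\wedge dz_N=\delta_z\Theta$, and let $x$ be a point of the Stein manifold $U=\{\delta_z\neq0\}$. Apply Theorem~\ref{thm:L2}(2) on $U$, with $\phi=\varphi$ and $s_j=z_j-z_j(x)$, and write the resulting form as $f\Theta$. Then $f(x)=\delta_z(x)$. The function $f$ is locally square-integrable on $M$, so it extends holomorphically across $M\setminus U$. Since $1+|s_j|^2\leq2(1+|w|^2)(1+|w(x)|^2)$, we have
\[
 \|f\|^2\leq Ce^{-\varphi(x)}(1+|w(x)|^2)^{2N}.
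\]
Combining this with $|f(x)|^2\leq\|f\|^2\sum_j|f_j(x)|^2$ gives
\[
 e^{\varphi}\,|\delta_z|^2\leq C(1+|w|^2)^{2N}\sum_{j=1}^q|f_j|^2
\]
on $U$, and hence on all of $M$. The right side is bounded by a power of $2+|w|$. As $z$ varies, the functions $\delta_z$ have no common zero, so they generate the unit ideal. Therefore $\sum_z|\delta_z|^2$ is bounded below by a negative power of $2+|w|$. Summing over $z$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}

\begin{proof}
Assume \eqref{eq:growth}. We begin by checking the hypotheses of Theorem~\ref{thm:demailly}. By Proposition~\ref{prop:psh}, $\varphi$ is a strictly plurisubharmonic exhaustion satisfying (a). The form
\[
 \beta=dd^ce^\varphi=e^\varphi(dd^c\varphi+d\varphi\wedge d^c\varphi)
\]
satisfies $0<\beta\leq2e^\varphi\omega$. Write $\beta^N=e^\psi\omega^N$. Then $\psi$ is smooth and $\psi\leq N\varphi+N\log2$. Since $\omega$ is Ricci-flat, we have $\ric(\beta)=-\frac12dd^c\psi$. This is (b).

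The critical set of $\varphi$ is the fixed locus, which is compact. A $C^2$-small perturbation with compact support therefore turns $\varphi$ into a strictly plurisubharmonic Morse function satisfying (c). The perturbation preserves (a) and (b), and it does not change $\sigma_t$ for large $t$. By Theorem~\ref{thm:demailly}, $(M,J)$ underlies a smooth affine variety whose coordinate ring $\cR$ contains all $\varphi$-polynomial functions. We show in three steps that $\cR=\cE$.

\emph{Step 1: $\cH\subset\cR$.} Suppose that $f$ is holomorphic and $\int|f|^2e^{-k\varphi}<\infty$. We have $dd^c\varphi\leq\omega$ and $d\varphi\wedge d^c\varphi\leq\omega$, so for large $t$,
\[
 \int_t^{t+1}\Bigl(\int|f|^2d\sigma_\tau\Bigr)d\tau
 =\int_{\{t<\varphi<t+1\}}|f|^2\,d\varphi\wedge d^c\varphi\wedge(dd^c\varphi)^{N-1}\leq C_f\,e^{kt}.
\]
Choose $\tau\in[t,t+1]$ with $\int|f|^2d\sigma_\tau\leq C_f\,e^{kt}$. The masses of the measures $\sigma_\tau$ lie between two positive constants. Monotonicity in $t$ and the concavity of the logarithm give
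\[
 \int\log(1+|f|^2)\,d\sigma_t\leq\int\log(1+|f|^2)\,d\sigma_\tau=O(t).
\]
So $f$ is $\varphi$-polynomial.

\emph{Step 2: $\cR\subset\cE$.} For $f\in\cH$, the set $\{(x,y):f(x)=f(y)\}$ is Zariski closed in $M\times M$ by Step~1. By Lemma~\ref{lem:separate}, the intersection of these sets is the diagonal, so finitely many of them already cut out the diagonal. Thus finitely many elements of $\cH$ define an injective morphism from $M$ to an affine space. In characteristic zero, such a morphism is birational onto the closure of its image. Every element of $\cR$ is therefore a quotient of two polynomials in elements of $\cH$. By Lemma~\ref{lem:L2} and Corollary~\ref{cor:division}, it lies in $\cE$.

\emph{Step 3: $\cE\subset\cR$.} Let $f\in\cE$. The subring $\cR\subset\cE$ has transcendence degree $N$, so $f$ is algebraic over it by Proposition~\ref{prop:dimension}. Choose a nonzero $a\in\cR$ such that $af$ is integral over $\cR$. Then $af$ is a holomorphic function of polynomial growth on a smooth affine variety, so it is regular. Thus $f$ is both rational and holomorphic, and hence $f\in\cR$.

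Conversely, suppose that $(M,J)$ underlies a smooth affine variety with coordinate ring $\cE$, and let $w$ be a closed algebraic embedding. By Proposition~\ref{prop:log}, we can choose a positive multiple $v$ of $\log(1+|w|^2)$ such that $v-\varphi$ tends to $+\infty$ at infinity. The sets $G_A=\{v<\varphi+A\}$ are then relatively compact, and they exhaust $M$ as $A\to\infty$. The comparison principle for the Monge--Amp\`ere operator \cite{BT} gives
\[
 \int_{G_A}(dd^c\varphi)^N\leq\int_{G_A}(dd^cv)^N\leq\int_M(dd^cv)^N .
\]
The last integral is finite, being a multiple of the degree of $w(M)$. Now \eqref{eq:growth} follows from Proposition~\ref{prop:psh}.
\end{proof}

\section{Consequences of Theorem~\ref{thm:criterion}}\label{sec:consequences}

To apply the criterion to integrable systems we need to know their volume growth. This is a computation of Duistermaat--Heckman type \cite{DH}.

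\begin{lemma}\label{lem:volume}
A scale-invariant integrable system has compact fixed locus and satisfies \eqref{eq:growth}.
\end{lemma}

\begin{proof}
Since $Vh_j=ia_jh_j$, the zeros of $V$ lie in the compact set $h^{-1}(0)$. On its complement, define
\[
 \alpha=\frac{\operatorname{Im}\sum_j\bar h_j\,dh_j}{\sum_ja_j|h_j|^2},
 \qquad \omega_0=\omega_I-d(\mu\alpha).
\]
The form $\alpha$ is invariant and $\alpha(V)=1$, so $\iota_Vd\alpha=0$. It is pulled back from $S^{2n-1}$ by $h/|h|$, so $(d\alpha)^n=0$. The form $\omega_0$ is closed, and $\iota_V\omega_0=0$ because $\iota_V\omega_I=-d\mu$.

Where $V\neq0$, a form of top degree that is killed by $\iota_V$ vanishes. This has two consequences. First, each form $\alpha\wedge(d\alpha)^j\wedge\omega_0^{N-1-j}$ is closed. Second,
\[
 \omega_I^N=(d\mu\wedge\alpha+\omega_0+\mu\,d\alpha)^N=N\,d\mu\wedge\alpha\wedge(\omega_0+\mu\,d\alpha)^{N-1}.
\]
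For $T$ larger than the maximum of $\mu$ on $h^{-1}(0)$, we therefore have
\[
 \frac{d}{dT}\int_{\{\mu\leq T\}}\omega_I^N
 =N\sum_{j=0}^{n-1}\binom{N-1}{j}T^j\int_{\{\mu=T\}}\alpha\wedge(d\alpha)^j\wedge\omega_0^{N-1-j}.
\]
By Stokes' theorem, the integrals on the right do not depend on $T$. So for large $T$, the function $\vol\{\mu\leq T\}$ is a polynomial of degree at most $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from Lemma~\ref{lem:volume} and Theorem~\ref{thm:criterion}. Part (2) then follows from Proposition~\ref{prop:log}.

For part (3), let $s_D$ be the canonical section of $\mathcal O(D)$, measured in a smooth Hermitian metric. For $L\geq1$, put $W_L=\{|s_D|\geq e^{-L}\}$. Let $w$ be a closed algebraic embedding of $M$. By the \L ojasiewicz inequality, each of $\log(2+|w|)$ and $\log(2+|s_D|^{-1})$ is bounded by a constant multiple of the other. The components of $w$ have exponential growth, and Proposition~\ref{prop:log} bounds $\varphi$ in terms of $w$. Hence there is a constant $C\geq1$ with
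\begin{equation}\label{eq:sandwich}
 B_L\subset W_{CL},\qquad W_L\subset\{\varphi\leq CL\}.
\end{equation}

The second inclusion and \eqref{eq:growth} give $\vol(W_L)=O(L^N)$. If $\Theta$ had a pole of order at least $2$ along a component of $D$, then $\int_{W_L}|\Theta\wedge\overline\Theta|$ would grow exponentially in $L$. So $\Theta\in H^0(\overline M,K_{\overline M}+D)$.

Let $q$ be the largest number of components of the polar divisor of $\Theta$ that pass through one point. Integrating in local coordinates gives $\vol(W_L)=O(L^q)$. By \eqref{eq:lower} and the first inclusion in \eqref{eq:sandwich}, we must have $q=N$.

Finally, a section of $m(K_{\overline M}+D)$ restricts on $M$ to $f\Theta^{\otimes m}$ for a regular function $f$. The same local computation gives $\int_{W_L}|f|^{2/m}=O(L^N)$. By \eqref{eq:lower} and \eqref{eq:sandwich}, the averages of $|f|^{2/m}$ over the balls $B_L$ are bounded. Theorem~\ref{thm:ricci}(1) shows that $f$ is bounded, and a bounded regular function on a connected variety is constant.
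\end{proof}

Because $\cE$ is defined by the metric, the algebraic structure is functorial.

\begin{corollary}\label{cor:functorial}
Every Lipschitz $J$-holomorphic map between scale-invariant integrable systems is a morphism of affine varieties. In particular, every $J$-holomorphic isometry is algebraic, whether or not it commutes with the circle actions.
\end{corollary}

\begin{proof}
Such a map pulls functions of exponential growth back to functions of exponential growth.
\end{proof}

\subsection{An application to character varieties}

We end by checking that for Higgs bundles the construction returns the expected variety.

\begin{example}\label{ex:higgs}
Let $\Sigma$ be a compact Riemann surface of genus at least $2$. Let $M$ be the moduli space of solutions $(A,\Phi)$ of Hitchin's equations on $\Sigma$, with coprime rank and degree. It is a scale-invariant integrable system, in which $h$ is the Hitchin map and $\mu$ is a multiple of $\|\Phi\|_{L^2}^2$. Taking the holonomy of $\nabla_A+\Phi+\Phi^*$ is a biholomorphism from $(M,J)$ to the twisted character variety $M_B$; see \cite{Hit,Sim}.

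The Bochner formula for Hitchin's equations gives $\Delta|\Phi|^2\geq-C|\Phi|^2$ on $\Sigma$, and hence $\sup|\Phi|\leq C\|\Phi\|_{L^2}$. The connection $\nabla_A$ is unitary, so the holonomy along a loop $\gamma$ has operator norm at most $\exp(C_\gamma\sqrt\mu)$. By \eqref{eq:distance}, all trace functions lie in $\cE$. They generate the coordinate ring of $M_B$, so $\spec\cE\to M_B$ is a morphism. It is also a biholomorphism, and therefore an isomorphism of varieties.

Thus the regular functions on $M_B$ are exactly the holomorphic functions of exponential growth for Hitchin's metric.
\end{example}

\end{document}
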